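\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ev}{\mathrm{e}}
\newcommand{\od}{\mathrm{o}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title[Optimal relaxation time for lozenge tilings]{On the optimal
$L^2$-relaxation time of local dynamics for lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a local irreversible Markov chain on the lozenge tilings of a
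region of width $n$ has $L^2$-relaxation time $O(n)$, whereas the heat bath
dynamics can need order $n^2$ sweeps. The chain is an overrelaxation
algorithm built from Bender--Knuth reflections. The bound is explicit and
holds between arbitrary floors and ceilings. For hexagons and for skew Young
tableaux, no local chain does better by more than a constant factor. The main
step is a Bochner-type inequality for random monotone surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Markov chains on lozenge tilings are a standard test case for Monte Carlo
methods in the presence of hard constraints and long-range correlations
\cite{LRS,Wilson04,CMT,LT}. The usual local chains are diffusive: in a region
of diameter $n$ they decorrelate after about $n^2$ sweeps. Irreversible
dynamics can sometimes replace a diffusive time by its square root
\cite{DHN,CLP}, and a basic problem is to find out when this can be done by
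local moves in an interacting system. In lattice field theory a common recipe
is overrelaxation \cite{Adler,Creutz,BW}, in which a variable is reflected
across its conditional distribution instead of being resampled. It is expected
to lower the dynamical exponent from $2$ to $1$, on the basis of simulations
and of exact computations for Gaussian fields \cite{Wolff}. We prove this
prediction for lozenge tilings, and we show that the exponent $1$ is optimal
among all local chains.

We describe tilings by their heights. A \emph{monotone surface} is a function
$h:\ZZ^2\to\ZZ$ that is nondecreasing in each coordinate. Fix two monotone
surfaces $h^-\le h^+$ which differ only on a finite set $\Lambda$, and let
$\pi$ be the uniform distribution on
\[
 \Omega=\{h \text{ monotone}:\ h^-\le h\le h^+\}.
\]
Given all other heights, the height at $v=(i,j)$ is uniform on the integer
interval $[A_v,B_v]$, where
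\[
 A_v=\max\{h(i-1,j),h(i,j-1),h^-(v)\},\qquad
 B_v=\min\{h(i+1,j),h(i,j+1),h^+(v)\}.
\]
For a refreshment probability $\gamma\in[0,1]$, an \emph{update} of $v$ is the
move
\begin{equation}\label{eqn:update}
 h(v)\ \longmapsto\
 \begin{cases}
  A_v+B_v-h(v), & \text{with probability } 1-\gamma,\\
  \text{a uniform point of } [A_v,B_v], & \text{with probability } \gamma.
 \end{cases}
\end{equation}
Call $v$ even or odd according to the parity of $i-j$. Sites of equal parity
do not interact. A \emph{sweep} updates all even sites independently, and then
all odd sites. Its transition operator is
\[
 K=T_\ev T_\od ,
\]
where $T_\ev$ and $T_\od$ are the operators of the two half-sweeps. A sweep
preserves $\pi$ and costs $|\Lambda|$ updates, since the other sites cannot
move. The choice $\gamma=1$ gives the heat bath dynamics.

This setting contains the following examples.
\begin{itemize}
\item Lozenge tilings of a hexagon with sides $a,b,c$, that is, plane
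partitions in an $a\times b\times c$ box. Here
$\Lambda=\{1,\dots,a\}\times\{1,\dots,b\}$. Outside $\Lambda$ the height is $c$
if $i>a$ or $j>b$, and $0$ otherwise.
\item Semistandard Young tableaux of a given skew shape with entries in
$\{1,\dots,n\}$. The diagonal $i-j=k$ lists, in increasing order, the parts of
the partition formed by the inner shape and the entries at most $k$. The list
is padded by zeros at one end and by a large constant at the other. Reflecting
this diagonal is the $k$-th Bender--Knuth involution \cite{BK,KB}.
\item Lozenge tilings of any bounded simply connected region cut out of a
tiling of the plane. Here $h^\pm$ are given by the highest and lowest tilings
of the region.
\end{itemize}

Since $K$ is not self-adjoint, we measure its speed by the norms of its powers.
For a Markov operator $K$ with a given stationary law, let
\[
 \trel(K)=\min\bigl\{s\ge1:\ \norm{K^sf}_{L^2}\le\tfrac12\norm{f}_{L^2}
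 \text{ for all } f \text{ of mean zero}\bigr\}.
\]
We want an explicit bound on $\trel(K)$ in terms of $\gamma$ and the width of
$\Lambda$ only.

Polynomial mixing for lozenge tilings was first proved by Luby, Randall and
Sinclair \cite{LRS}, for a chain that moves a tower of cubes in one column at a
time. Wilson \cite{Wilson04} showed that on a regular hexagon of side $n$ this
chain has relaxation time of order $n^2$ sweeps and mixing time of order
$n^2\log n$ sweeps. For single-cube moves, mixing in time $n^{2+o(1)}$ was
obtained in \cite{CMT} for nearly planar boundary conditions, and in \cite{LT}
when the limit shape has no frozen region. All these bounds are diffusive.
Tilings can also be sampled exactly, by global linear algebra \cite{Wilson97}
or, for hexagons, by a shuffle that changes the region \cite{BG}. Those methods
are not local chains on $\Omega$, and we do not claim to improve on them.

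The deterministic sweep with $\gamma=0$ is a piecewise linear version of the
gyration map of \cite{SW}, and Markov chains made of randomly applied toggles
were studied in \cite{DLN}. Square-root acceleration for processes in
continuous space was proved in \cite{CLW,LW} and put in the framework of lifts
in \cite{EL}; see \cite{FPI} for a recent discrete-time theory. We are not aware
of an earlier proof of such an acceleration for a two-dimensional height model
with integer values.

\subsection*{Notations}
We write $\ip{\cdot}{\cdot}$ and $\norm{\cdot}$ for the inner product and norm
of $L^2(\pi)$, and $L^2_0$ for the functions of mean zero. We set
$x_\pm=\max\{\pm x,0\}$. Let $D_k=\{(i,j):i-j=k\}$. We denote by $P_k$ the
conditional expectation given the heights outside $D_k$, and we put
$Q_k=I-P_k$. For a parity $\sigma\in\{\ev,\od\}$, the conditional expectation
given the heights of the other parity is $E_\sigma$. Finally,
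\[
 \opL_\sigma=\sum_{k\text{ of parity }\sigma}Q_k,\qquad
 \opL=\opL_\ev+\opL_\od .
\]
Thus $-\opL$ generates the reversible dynamics that resamples each diagonal at
rate one.

\subsection{Assumptions and Main Results}
The first assumption only names the width of the region. It always holds for
some $n$ after a translation.

\begin{assumption}[Width]\label{ass:width}
The set $\Lambda$ is contained in $D_1\cup\dots\cup D_{n-1}$, where $n\ge2$.
\end{assumption}

The second is needed only for lower bounds.

\begin{assumption}[No obstacles]\label{ass:free}
We have $n\ge3$ and $|\Omega|\ge2$, and $\Omega$ contains every monotone
surface that agrees with $h^-$ outside $D_1\cup\dots\cup D_{n-1}$.
\end{assumption}

Apart from the cases $n\le2$ or $|\Omega|=1$, both assumptions hold for skew
tableaux, and for hexagons with $n=a+b$. In the third example,
Assumption~\ref{ass:width} holds with $n$ at most a constant times the diameter
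of the region.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:width}, for every $\gamma\in(0,1]$,
\begin{equation}\label{eqn:main}
 \trel(K)\le \frac{89}{\gamma}+8\gamma n^2 .
\end{equation}
In particular, for $\gamma=1/n$, all $f\in L^2_0$ and all integers $s\ge0$,
\[
 \norm{K^sf}\le 2\cdot 2^{-s/(97n)}\norm{f}.
\]
\end{theorem}

The bound does not depend on the number of sites in a diagonal, on the range of
the heights, or on the barriers. In particular, frozen regions are allowed.

To state its optimality, we call a Markov chain \emph{local with range $R$} if
it has the following form. Its state is a family $(\omega_k)_{k\in\ZZ}$, where
$\omega_k$ consists of the heights on $D_k$ and of arbitrary auxiliary
variables. In one step, the new value of $\omega_k$ is a function of the pairs
$(\omega_l,\zeta_l)$ with $|l-k|\le R$, where the $\zeta_l$ are fresh
independent random variables. A sweep is local with range $2$.

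\begin{theorem}\label{thm:lower}
Suppose that Assumptions~\ref{ass:width} and~\ref{ass:free} hold.
\begin{enumerate}
\item For every $\gamma\in(0,1]$ we have
$\trel(K)\ge\max\{1/(2\gamma),\ \gamma n^2/(8\pi^2)\}$.
\item Consider any local chain with range $R\ge1$, and any stationary law of it
under which the heights are uniform on $\Omega$. Its relaxation time is at
least $(n-4)/(4R)$.
\end{enumerate}
\end{theorem}

\noindent Both theorems are proved in Section~\ref{sec:proofs}.

So \eqref{eqn:main} has the right order for every $\gamma$, and the best
refreshment probability is of order $1/n$. Table~\ref{tab:rate} shows the
outcome for a regular hexagon.

\begin{table}[htb]
\centering
\begin{tabular}{c|c|c}
 & sweeps & site updates\\ \hline\hline
 heat bath, $\gamma=1$ & $\Theta(n^2)$ & $\Theta(n^4)$\\ \hline
 overrelaxation, $\gamma=1/n$ & $\Theta(n)$ & $\Theta(n^3)$\\ \hline
 any local chain of bounded range & at least $cn$ & ---
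\end{tabular}
\caption{Relaxation times for a regular hexagon of width $n$.}
\label{tab:rate}
\end{table}

Compared with the relaxation time in \cite{Wilson04}, we gain a factor of order
$n$ while still moving one column at a time. If the initial law has density at
most $M$ with respect to $\pi$, then $O(n\log(2M/\varepsilon))$ sweeps reach
total variation distance $\varepsilon$. We stress that this is an $L^2$ result.
It does not improve Wilson's bound on the mixing time from the worst initial
state, and whether that time is $O(n\log n)$ for \eqref{eqn:update} on the
regular hexagon is left open.

We end the introduction with an outline of the proof. A half-sweep satisfies
the energy estimate
\[
 \norm{f}^2-\norm{T_\sigma f}^2\ge\gamma\norm{(I-E_\sigma)f}^2 .
\]
At a single time the right side may vanish. We therefore bound the sum of
$\norm{f}^2$ along a trajectory by the sum of the dissipations. This scheme
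comes from the variational approach to hypocoercivity of \cite{AAMN}. Its
combination with Bochner's inequality, which produces square-root rates, is due
to \cite{CLW} for Langevin dynamics and to \cite{LW} for processes with random
refreshment. Here the role of the velocity is played by the displacements
$h(v)-(A_v+B_v)/2$. A reflection changes the sign of any function that is
linear in these displacements. The main task is to show that slowly relaxing
functions are almost linear in them, and this is the content of
Lemma~\ref{lem:bochner}.

\section{Proofs}\label{sec:proofs}

We assume $|\Omega|\ge2$, as there is nothing to prove otherwise. Given
$f_0\in L^2_0$, define
\[
 f_{t+1}=T_{\sigma(t)}f_t,\qquad v_t=\norm{(I-E_{\sigma(t)})f_t},
\]
where $\sigma(0)=\od$ and the parity $\sigma(t)$ alternates. Thus
$f_{2s}=K^sf_0$. Theorem~\ref{thm:main} rests on the following
Poincar\'e-type inequality along trajectories.

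\begin{theorem}\label{thm:poincare}
Under Assumption~\ref{ass:width}, for all $\gamma\in[0,1]$ and $m\ge1$,
\begin{equation}\label{eqn:poincare}
 \sum_{t=1}^m\norm{f_t}^2\le 4n\norm{f_0}^2
 +(42+2\gamma^2n^2)\sum_{t=0}^{m-1}v_t^2 .
\end{equation}
\end{theorem}

\begin{remark}
The case $\gamma=0$ is a statement about the deterministic sweep. If
$f\in L^2_0$ is invariant under it, then $f_t$ alternates between $f$ and
$T_\od f=T_\ev f$. Dividing \eqref{eqn:poincare} by $m$ and letting
$m\to\infty$ gives
\[
 \norm{f}^2\le21\bigl(\norm{(I-E_\ev)f}^2+\norm{(I-E_\od)f}^2\bigr).
\]
So the invariants of gyration satisfy a Poincar\'e inequality with a universal
constant.
\end{remark}

Let $\Pi_k$ be the orthogonal projection onto the functions
\[
 \sum_{v\in D_k}c_v\Bigl(h(v)-\frac{A_v+B_v}{2}\Bigr),
\]
where the coefficients $c_v$ are arbitrary functions of the heights outside
$D_k$. These functions lie in the range of $Q_k$, so $N_k=Q_k-\Pi_k$ is also an
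orthogonal projection. It extracts the nonlinear dependence on $D_k$. The next
lemma bounds a discrete Hessian of $g$ by $\opL g$, with no lower order term.

\begin{lemma}[Bochner-type inequality]\label{lem:bochner}
For every $g\in L^2(\pi)$,
\begin{equation}\label{eqn:bochner}
 \frac29\sum_k\norm{N_kg}^2+\sum_{|k-l|\ge2}\norm{Q_kQ_lg}^2\le\norm{\opL g}^2,
\end{equation}
where the second sum is over ordered pairs. Moreover,
$\opL\ge1-\cos(\pi/n)\ge2/n^2$ on $L^2_0$.
\end{lemma}

The gap bound is the one that the coupling method of \cite{Wilson04} gives; the
new part is \eqref{eqn:bochner}. We prove the lemma in
Sections~\ref{sec:two} and~\ref{sec:bochner}. We also need two elementary
lemmas. The first recalls the discrete Chebyshev polynomials.

\begin{lemma}\label{lem:cheb}
Let $e_0,\dots,e_{Z-1}$ be the orthonormal polynomials of the uniform
probability measure on $\{1,\dots,Z\}$. Then $e_j(Z+1-x)=(-1)^je_j(x)$. If
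$u=\sum_{j\ge1}u_je_j$ and $\Phi(s)=\sum_{x\le s}u(x)$, then
\begin{equation}\label{eqn:cheb}
 \sum_{s=1}^{Z-1}\frac{\Phi(s)^2}{Z\,s(Z-s)}=\sum_{j\ge1}\frac{u_j^2}{j(j+1)} .
\end{equation}
\end{lemma}

\begin{proof}
The parity follows from the symmetry of the measure. Put
\[
 \Psi_w(s)=s(Z-s)\bigl(w(s)-w(s+1)\bigr),\qquad
 \mathcal Aw(s)=\Psi_w(s)-\Psi_w(s-1),
\]
with $\Psi_w(0)=\Psi_w(Z)=0$. The operator $\mathcal A$ is symmetric, with
quadratic form $\sum_{s=1}^{Z-1}\Psi_w(s)^2/(Z\,s(Z-s))$. It maps $s^j$ to
$j(j+1)s^j$ plus terms of lower degree, so $\mathcal Ae_j=j(j+1)e_j$. For
$w=\sum_{j\ge1} u_je_j/(j(j+1))$ we have $\mathcal Aw=u$, hence $\Psi_w=\Phi$.
Both sides of \eqref{eqn:cheb} equal the quadratic form at $w$.
\end{proof}

The second translates Lemma~\ref{lem:bochner} into estimates for a half-sweep.

\begin{lemma}\label{lem:half}
The operators $T_\sigma$, $E_\sigma$, $\opL_\sigma$ and
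$G_\sigma:=(T_\sigma+1-\gamma)\opL_\sigma$ are self-adjoint and commute. The
ranges of $I-T_\sigma$, $\opL_\sigma$ and $G_\sigma$ lie in that of
$I-E_\sigma$. For every $g$,
\begin{align}
 \norm{T_\sigma g}^2&\le\norm{g}^2-\gamma\norm{(I-E_\sigma)g}^2,
 \label{eqn:energy}\\
 \norm{(I-E_\sigma)g}^2&\le\ip{g}{\opL g},\label{eqn:first}\\
 \norm{\opL_\sigma g}^2&\le\ip{g}{\opL g}+\norm{\opL g}^2,\label{eqn:Ls}\\
 \norm{G_\sigma g}^2&\le18\norm{\opL g}^2.\label{eqn:G}
\end{align}
\end{lemma}

\begin{proof}
Fix the heights of the other parity. The heights of parity $\sigma$ are then
independent and uniform on intervals. Products of the polynomials of
Lemma~\ref{lem:cheb}, with degree $j_v$ at the site $v$, form an orthonormal
basis. All the operators in the statement are diagonal in this basis, and so
are $Q_k$ and $N_k$ for $k$ of parity $\sigma$.

Consider one basis vector. The eigenvalue of $Q_k$ is $1$ exactly when
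$\sum_{v\in D_k}j_v\ge1$, and that of $N_k$ is $1$ exactly when
$\sum_{v\in D_k}j_v\ge2$. The eigenvalue $\mu$ of $\opL_\sigma$ is the number of
diagonals of positive degree, and that of $I-E_\sigma$ is $\min\{\mu,1\}$. The
eigenvalue of $T_\sigma$ is
\[
 \prod_{v:\,j_v\ge1}(-1)^{j_v}(1-\gamma).
\]
This gives the statement on ranges, \eqref{eqn:energy} and \eqref{eqn:first}.

The sum of $Q_kQ_l$ over ordered pairs $k\ne l$ of parity $\sigma$ has
eigenvalue $\mu^2-\mu$, so \eqref{eqn:Ls} follows from \eqref{eqn:bochner}.
Finally, the eigenvalue of $G_\sigma$ vanishes when $\sum_vj_v\le1$, and its
square is always at most $4\mu^2$. For $\mu\ge2$ we have
$4\mu^2\le8(\mu^2-\mu)$. For $\mu=1$ and $\sum_v j_v\ge2$, one of the $N_k$ has
eigenvalue $1$. Therefore
\[
 \norm{G_\sigma g}^2\le4\sum_k\norm{N_kg}^2
 +8\sum_{|k-l|\ge2}\norm{Q_kQ_lg}^2\le18\norm{\opL g}^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
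We work in $L^2_0$, where $\opL$ is invertible. Set
\[
 \Theta=(I+\opL^{-1})^{1/2},\qquad
 u_t=\opL^{-1}\opL_{\sigma(t)}f_t,\qquad
 r_t=\opL^{-1}G_{\sigma(t)}f_t .
\]
By Lemma~\ref{lem:bochner}, $\norm{\Theta}^2\le1+n^2/2\le n^2$. We have
$\opL=\opL_{\sigma(t+1)}+\opL_{\sigma(t)}$ and
$\opL_\sigma T_\sigma=G_\sigma-(1-\gamma)\opL_\sigma$. Hence
\begin{equation}\label{eqn:momentum}
 f_{t+1}=u_{t+1}-(1-\gamma)u_t+r_t .
\end{equation}
We claim that
\begin{equation}\label{eqn:three}
 \norm{\Theta^{-1}u_t}\le v_t,\qquad
 \norm{r_t}\le\sqrt{18}\,v_t,\qquad
 \norm{\Theta(f_{t+1}-f_t)}\le\sqrt8\,v_t .
\end{equation}

Write $\sigma=\sigma(t)$ and let $\psi\in L^2_0$. For
$g=\opL^{-1}\Theta^{-1}\psi$, the right side of \eqref{eqn:Ls} equals
$\norm{\Theta\opL g}^2=\norm{\psi}^2$. Thus
\[
 \ip{\Theta^{-1}u_t}{\psi}=\ip{(I-E_\sigma)f_t}{\opL_\sigma g}\le v_t\norm{\psi}.
\]
In the same way, \eqref{eqn:G} gives
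\[
 \ip{r_t}{\psi}=\ip{(I-E_\sigma)f_t}{G_\sigma\opL^{-1}\psi}
 \le\sqrt{18}\,v_t\norm{\psi}.
\]
For the third bound let $w=f_{t+1}-f_t=(T_\sigma-I)(I-E_\sigma)f_t$, so that
$\norm{w}\le2v_t$. By \eqref{eqn:first},
\[
 \ip{w}{\opL^{-1}w}=\ip{w}{(I-E_\sigma)\opL^{-1}w}
 \le\norm{w}\,\ip{w}{\opL^{-1}w}^{1/2}.
\]
Hence $\norm{\Theta w}^2=\norm w^2+\ip{w}{\opL^{-1}w}\le2\norm{w}^2$, and
\eqref{eqn:three} is proved. In particular $\norm{u_t}\le nv_t$.

Now pair \eqref{eqn:momentum} with $f_{t+1}$:
\[
 \norm{f_{t+1}}^2=\ip{f_{t+1}}{u_{t+1}}-\ip{f_t}{u_t}
 -\ip{f_{t+1}-f_t}{u_t}+\ip{f_{t+1}}{\gamma u_t+r_t}.
\]
The first two terms telescope, like the corrector term in \cite{DMS}. By
\eqref{eqn:energy} the norms $\norm{f_t}$ do not increase, so
$|\ip{f_t}{u_t}|\le n\norm{f_0}^2$. Let $S=\sum_{t=1}^m\norm{f_t}^2$ and
$V=\sum_{t=0}^{m-1}v_t^2$. Summing over $t$ and using \eqref{eqn:three}, we get
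\[
 S\le2n\norm{f_0}^2+\sqrt8\,V+(\gamma n+\sqrt{18})\sqrt{SV}.
\]
The last term is at most $S/2+(\gamma^2n^2+18)V$. Since $2\sqrt8<6$, this
yields \eqref{eqn:poincare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Summing \eqref{eqn:energy} gives $\gamma\sum_tv_t^2\le\norm{f_0}^2$. We apply
Theorem~\ref{thm:poincare} with $m=2s$, and use the monotonicity of
$\norm{f_t}$ together with $4n\le2/\gamma+2\gamma n^2$:
\[
 2s\norm{K^sf_0}^2\le\Bigl(4n+\frac{42}{\gamma}+2\gamma n^2\Bigr)\norm{f_0}^2
 \le\Bigl(\frac{44}\gamma+4\gamma n^2\Bigr)\norm{f_0}^2 .
\]
So $\norm{K^sf_0}\le\frac12\norm{f_0}$ for
$s=\lceil88/\gamma+8\gamma n^2\rceil$, which proves \eqref{eqn:main}. The
exponential decay follows by iteration.
\end{proof}

\begin{remark}
We used only three facts about the eigenvalues of $T_\sigma$: they equal $1$ in
total degree zero, they equal $-(1-\gamma)$ in total degree one, and they have
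modulus at most $1-\gamma$ otherwise. These facts remain true if a single coin
decides whether the whole half-sweep reflects or resamples.
Theorem~\ref{thm:main} therefore also covers this hybrid form of the algorithm.
\end{remark}

It remains to prove Lemma~\ref{lem:bochner} and Theorem~\ref{thm:lower}. We
begin with an inequality for two adjacent diagonals.

\subsection{Two adjacent diagonals}\label{sec:two}
Fix $k$ and condition on the heights outside $D_k\cup D_{k+1}$. In this
subsection, expectations and norms refer to the conditional law. Let $X$ be the
heights on one of the two diagonals and $Y$ the heights on the other. Let $\Pi$
and $N$ be the projections defined above for the diagonal of $X$.

\begin{lemma}\label{lem:two}
Let $a$ be a function of $X$ with mean zero, and let $b=\EE[a\mid Y]$. Then
\begin{equation}\label{eqn:two}
 4\norm{b}^2+\tfrac23\norm{Na}^2\le\norm{a}^2 .
\end{equation}
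\end{lemma}

Thus the maximal correlation of $X$ and $Y$ is at most $1/2$, and a function
that nearly attains $1/2$ is nearly linear. To prove this we insert an
auxiliary variable between $X$ and $Y$.

For $\theta>0$ let $\varphi_\theta(i)$ be the coefficient of $x^i$ in
$(1-x)^{-\theta}$. That is,
$\varphi_\theta(i)=\theta(\theta+1)\cdots(\theta+i-1)/i!$ for $i\ge0$, and
$\varphi_\theta(i)=0$ for $i<0$. Note that $\varphi_1(i)=1$ for $i\ge0$, and
that $\sum_{i\le j}\varphi_\theta(i)=\varphi_{\theta+1}(j)$.

\begin{lemma}\label{lem:bead}
Fix $\theta\in(0,1]$ and $M\ge1$. For integers $p,q\ge0$, let
$\nu^\theta_{p,q}$ be the probability measure on $\{-p,\dots,q\}$ proportional
to
\[
 M^{\mathbf 1\{d=0\}}\,\varphi_\theta(p-d_-)\,\varphi_\theta(q-d_+).
\]
If $|p-p'|+|q-q'|=1$, then $\nu^\theta_{p,q}$ and $\nu^\theta_{p',q'}$ have a
coupling $(d,d')$ with $\EE|d-d'|\le1/(1+\theta)$.
\end{lemma}

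\begin{proof}
By symmetry we may assume that $(p',q')=(p,q+1)$. Divide the weights by
$\varphi_\theta(p)\varphi_\theta(q)$. Since
$\varphi_{1+\theta}(q-1)/\varphi_\theta(q)=q/\theta$, the positive, zero and
negative values of $d$ have total weights $q/\theta$, $M$ and $p/\theta$. For
$1\le t\le q$,
\[
 \PP(d\ge t)=\frac{q}{p+q+\theta M}\,
 \frac{\varphi_{1+\theta}(q-t)}{\varphi_{1+\theta}(q-1)}
 =\frac{q}{p+q+\theta M}\prod_{i=1}^{t-1}\frac{q-i}{q-i+\theta}.
\]
The same formula with $p$ and $q$ exchanged gives $\PP(d\le-t)$. Hence $d$ is
stochastically increasing in $q$. Under a monotone coupling, $\EE|d-d'|$ is
therefore the difference of the means. Summing the tails gives
\[
 \EE d=\frac{q(q+\theta)-p(p+\theta)}{(1+\theta)(p+q+\theta M)}
 =\frac{(q-p)\varrho}{1+\theta},\qquad
 \varrho=\frac{p+q+\theta}{p+q+\theta M}\in(0,1].
\]
Treating $q$ as a real variable, we conclude with
\[
 \partial_q\bigl((q-p)\varrho\bigr)
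 =\varrho+\frac{(q-p)(1-\varrho)}{p+q+\theta M}
 \le\varrho+\varrho(1-\varrho)\le1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
\emph{Step 1: cells and depths.}
The sites of $D_k\cup D_{k+1}$ form an increasing staircase path. Take a finite
segment of it that contains all its sites in $\Lambda$, and let
$z_1,\dots,z_J$ be the heights along the segment. They belong alternately to
$X$ and $Y$. Their law is uniform on the integer solutions of
\[
 z_1\le z_2\le\dots\le z_J,\qquad l_j\le z_j\le u_j,
\]
where $l_j$ and $u_j$ come from the barriers and from the neighbors outside the
two diagonals. The upper outside neighbor of the $j$-th site is the lower
outside neighbor of the $(j+2)$-th site. Hence
\begin{equation}\label{eqn:sep}
 u_j\le l_{j+2}.
\end{equation}
Replace $l_j$ and $u_j$ by the smallest and largest values that $z_j$ actually
takes. This preserves the set of solutions and \eqref{eqn:sep}, and it makes
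both sequences nondecreasing. Put $u_0=-\infty$ and $l_{J+1}=+\infty$.

Call the pair $(j,j+1)$ a \emph{cell}, with capacity $c_j=(u_j-l_{j+1})_+$.
Define the \emph{depth} of the $j$-th site by
\[
 d_j=(z_j-l_{j+1})_+-(u_{j-1}-z_j)_+ .
\]
By \eqref{eqn:sep}, at most one of the two terms is nonzero. As $z_j$ runs over
$[l_j,u_j]$, the depth takes each nonzero value in $[-c_{j-1},c_j]$ exactly
once. It vanishes on the interval
$[\max\{l_j,u_{j-1}\},\min\{u_j,l_{j+1}\}]$, which has $M_j\ge1$ points. The
constraint $z_j\le z_{j+1}$ is equivalent to
\[
 (d_j)_++(d_{j+1})_-\le c_j .
\]
In a given cell, we write $\xi$ for the summand on the left that belongs to
$X$, $\eta$ for the one that belongs to $Y$, and $c$ for the capacity. The
constraint is then $\xi+\eta\le c$.

Let $d_X$ and $d_Y$ be the two depth vectors. Since $d_X=0$ is compatible with
every $d_Y$, the vector $d_Y$ ranges over a full product of intervals. Given
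$Y$, the coordinates of $d_X$ are independent with laws $\nu^1_{p,q}$. Here
$M=M_j$, and $p$ and $q$ are the values of $c-\eta$ in the cells to the left and
to the right of the site. A missing cell contributes $0$. In particular, $b$ is
a function of $d_Y$.

\smallskip
\emph{Step 2: the auxiliary variable.}
Fix $\varepsilon\in(0,1)$. Independently for each cell, and independently of
$(X,Y)$, draw $U$ from the Beta$(\varepsilon,1-\varepsilon)$ law. Given $U$,
draw independent Bernoulli$(U)$ variables $\chi_1,\dots,\chi_c$. Set
\begin{equation}\label{eqn:w}
 w=\eta+\sum_{\eta<i\le c-\xi}\chi_i
 =\sum_{i\le\eta}(1-\chi_i)+\sum_{i\le c-\xi}\chi_i ,
\end{equation}
and let $W$ be the vector of these variables. It ranges over the product of the
intervals $[0,c]$. By the formula for the beta-binomial law, the joint law of
$(X,W,Y)$ is proportional to
\begin{equation}\label{eqn:joint}
 \prod_{\text{cells}}\varphi_\varepsilon(w-\eta)\,
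 \varphi_{1-\varepsilon}(c-w-\xi).
\end{equation}
This product vanishes unless all the constraints $\xi+\eta\le c$ hold. Hence $X$
and $Y$ are conditionally independent given $W$. Moreover, given $W$, the
coordinates of $d_Y$ are independent with laws $\nu^\varepsilon_{p,q}$, where
$p$ and $q$ are the values of $w$ in the two adjacent cells.

\smallskip
\emph{Step 3: contraction between $W$ and $Y$.}
Let $\psi$ be a function of $d_Y$ that is $1$-Lipschitz for the $\ell^1$
distance. Each coordinate of $W$ influences only one coordinate of $d_Y$. By
Lemma~\ref{lem:bead}, the function $\psi_1=\EE[\psi\mid W]$ is
$(1+\varepsilon)^{-1}$-Lipschitz.

Take two values $d_Y$ and $d_Y'$ at distance one. They differ in the value of
$\eta$ in exactly one cell. By Lemma~\ref{lem:bead} with $\theta=1$, the two
conditional laws of $d_X$ have a coupling with $\EE|d_X-d_X'|_1\le1/2$. Use the
same variables $\chi_i$ for both copies in \eqref{eqn:w}. Since
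$\EE\chi_i=\varepsilon$ and $\sum_{\text{cells}}|\xi-\xi'|=|d_X-d_X'|_1$, we get
\[
 \EE|W-W'|_1\le(1-\varepsilon)+\frac\varepsilon2 .
\]
Therefore $\Gamma\psi:=\EE[\psi_1\mid d_Y]$ is $\kappa$-Lipschitz, where
\[
 \kappa=\frac{1-\varepsilon/2}{1+\varepsilon}.
\]

We pass to $L^2$ by the standard argument of \cite{Chen}. The operator $\Gamma$
is self-adjoint and nonnegative. Applying the Lipschitz bound to its
nonconstant eigenfunctions shows that $\Gamma\le\kappa$ on functions of mean
zero. So the conditional expectation from centered functions of $d_Y$ to
functions of $W$ has norm at most $\sqrt\kappa$, and so has its adjoint.

Let $\tilde a=\EE[a\mid W]$. Conditional independence gives
$b=\EE[\tilde a\mid d_Y]$. Hence
$\norm b^2\le\kappa\norm{\tilde a}^2=\kappa(\norm b^2+\norm{\tilde a-b}^2)$,
and thus
\begin{equation}\label{eqn:eps}
 \frac{3\varepsilon}{2(1+\varepsilon)}\norm b^2\le\norm{\tilde a-b}^2 .
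\end{equation}

\smallskip
\emph{Step 4: the limit $\varepsilon\to0$.}
All state spaces are finite, and the constants in $O(\cdot)$ may depend on them
and on $a$. We have $\varphi_\varepsilon(0)=1$,
$\varphi_\varepsilon(t)=\varepsilon/t+O(\varepsilon^2)$ for $t\ge1$, and
$\varphi_{1-\varepsilon}(t)=1+O(\varepsilon)$ for $t\ge0$. By
\eqref{eqn:joint}, the law of $X$ given $W$ is within $O(\varepsilon)$ of the
uniform law on the set where $\xi\le c-w$ in every cell. Given $Y$, there are
three cases.
\begin{itemize}
\item If $w=\eta$ in every cell, then $\tilde a-b=O(\varepsilon)$.
\item Suppose that $w=\eta+t$ in one given cell, with $1\le t\le c-\eta$, and
that $w=\eta$ elsewhere. Let $H$ be the event that $\xi\le c-\eta-t$ in that
cell. This case has probability
$(\varepsilon/t)\PP(H\mid Y)+O(\varepsilon^2)$, and in it
$\tilde a=\EE[a\mid Y,H]+O(\varepsilon)$.
\item All other outcomes have total probability $O(\varepsilon^2)$.
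\end{itemize}
Dividing \eqref{eqn:eps} by $\varepsilon$ and passing to the limit, we obtain
\begin{equation}\label{eqn:limit}
 \frac32\norm b^2\le\EE\sum_{\text{cells}}\ \sum_{t=1}^{c-\eta}
 \frac{\PP(H\mid Y)}{t}\bigl(\EE[a\mid Y,H]-b\bigr)^2 .
\end{equation}

Fix $Y$ and one site of $X$, with parameters $p,q,M$ as in Step~1. Identify its
conditional interval with $\{1,\dots,Z\}$, where $Z=p+M+q$. Let $u(x)$ be the
conditional mean of $a-b$ when this site is at the point $x$. Then $u$ has mean
zero; let $\Phi$ and $u_j$ be as in Lemma~\ref{lem:cheb}.

For the cell on the right, $H$ says that the site avoids the last $t$ points of
its interval, where $t\le q$. The corresponding term of \eqref{eqn:limit} is
\[
 \frac{Z-t}{Z\,t}\Bigl(\frac{\Phi(Z-t)}{Z-t}\Bigr)^2
 =\frac{\Phi(s)^2}{Z\,s(Z-s)},\qquad s=Z-t\ge p+M .
\]
Since $\Phi(Z)=0$, the cell on the left gives the same expression with
$s=t\le p$. No value of $s$ occurs twice. By \eqref{eqn:cheb}, the two cells
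contribute at most
\[
 \frac12u_1^2+\frac16\sum_{j\ge2}u_j^2 .
\]

The $u_j$ are the coefficients of $a$ on those product basis vectors that
involve this site only. Sum over the sites of $X$ and average over $Y$. The
terms $u_1^2$ add up to $\norm{\Pi a}^2$, and the terms with $j\ge2$ add up to
at most $\norm{Na}^2$. Hence
\[
 3\norm b^2\le\norm{\Pi a}^2+\tfrac13\norm{Na}^2 .
\]
Since $\norm a^2=\norm b^2+\norm{\Pi a}^2+\norm{Na}^2$, this is
\eqref{eqn:two}.
\end{proof}

\subsection{The Bochner-type inequality}\label{sec:bochner}
We expand $\opL^2$ and treat adjacent diagonals in pairs. This way of squaring a
generator is familiar from \cite{Knabe,BCDP}, and the gap estimate below is the
angle criterion of \cite{Kassabov}.

\begin{lemma}\label{lem:pair}
For $g\in L^2(\pi)$ let
$\B_k(g)=\frac12\norm{Q_kg}^2+\frac12\norm{Q_{k+1}g}^2+2\ip{Q_kg}{Q_{k+1}g}$.
Then
\[
 \norm{N_kg}^2+\norm{N_{k+1}g}^2\le9\,\B_k(g),\qquad
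 \ip{Q_kg}{Q_{k+1}g}\ge-\tfrac12\norm{Q_kg}\,\norm{Q_{k+1}g}.
\]
\end{lemma}

\begin{proof}
It suffices to prove both inequalities conditionally on the heights outside
$D_k\cup D_{k+1}$. We can then average, using Cauchy--Schwarz for the second
one. Let $X$ and $Y$ be the heights on $D_k$ and $D_{k+1}$. Up to a constant,
\[
 g=a(X)+b(Y)+r,
\]
where $a$ and $b$ have mean zero, and $r$ is orthogonal to all functions of $X$
and to all functions of $Y$. Then $Q_kg=Q_ka+r$ and $Q_{k+1}g=Q_{k+1}b+r$, and
$r$ is orthogonal to $Q_ka$ and to $Q_{k+1}b$. In particular
\[
 \B_k(g)=\B_k(a+b)+3\norm r^2 .
\]

Take a singular value decomposition of $P_k$, viewed as a map from centered
functions of $X$ to centered functions of $Y$. Its adjoint is $P_{k+1}$. By
Lemma~\ref{lem:two}, its singular values $\rho_i$ lie in $[0,1/2]$. Let
$\alpha_i$ and $\beta_i$ be the coordinates of $a$ and $b$ in the two singular
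bases, padded with zeros if the dimensions differ. Then
\begin{gather*}
 \norm{Q_ka}^2=\sum_i(1-\rho_i^2)\alpha_i^2,\qquad
 \norm{Q_{k+1}b}^2=\sum_i(1-\rho_i^2)\beta_i^2,\\
 \ip{Q_ka}{Q_{k+1}b}=-\sum_i\rho_i(1-\rho_i^2)\alpha_i\beta_i .
\end{gather*}
The second claim follows by Cauchy--Schwarz. These formulas also give
\[
 \B_k(a+b)\ge\frac34\sum_i\bigl(\tfrac12-\rho_i\bigr)(\alpha_i^2+\beta_i^2).
\]
Apply Lemma~\ref{lem:two} to $a$, and then to $b$ with the two diagonals
exchanged. As $1-4\rho_i^2\le4(\frac12-\rho_i)$, we find
\[
 \norm{N_ka}^2+\norm{N_{k+1}b}^2
 \le\frac32\sum_i(1-4\rho_i^2)(\alpha_i^2+\beta_i^2)\le8\,\B_k(a+b).
\]
Finally $N_kg=N_ka+N_kr$ and $N_{k+1}g=N_{k+1}b+N_{k+1}r$. The triangle and
Cauchy--Schwarz inequalities yield
\[
 \norm{N_kg}^2+\norm{N_{k+1}g}^2
 \le\Bigl(\sqrt{8\B_k(a+b)}+\sqrt2\,\norm r\Bigr)^2
 \le\bigl(8+\tfrac23\bigr)\B_k(g). \qedhere
\]
\end{proof}

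\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
Two nonadjacent diagonals are conditionally independent given the rest. So
$Q_k$ and $Q_l$ commute for $|k-l|\ge2$, and then
$\ip{Q_kg}{Q_lg}=\norm{Q_kQ_lg}^2$. Since $Q_k=0$ unless $1\le k\le n-1$,
\[
 \norm{\opL g}^2=\sum_{k=0}^{n-1}\B_k(g)+\sum_{|k-l|\ge2}\norm{Q_kQ_lg}^2 .
\]
Each diagonal $D_1,\dots,D_{n-1}$ appears in two of the forms $\B_k$. The first
part of Lemma~\ref{lem:pair} therefore gives \eqref{eqn:bochner}.

With $q_k=\norm{Q_kg}$, the second part gives
\[
 \norm{\opL g}^2\ge\sum_{k=1}^{n-1}q_k^2-\sum_{k=1}^{n-2}q_kq_{k+1}
 \ge\Bigl(1-\cos\frac\pi n\Bigr)\sum_kq_k^2
 =\Bigl(1-\cos\frac\pi n\Bigr)\ip{g}{\opL g}.
\]
Here we used that the adjacency matrix of a path with $n-1$ vertices has
largest eigenvalue $2\cos(\pi/n)$. So every nonzero eigenvalue of $\opL$ is at
least $1-\cos(\pi/n)=2\sin^2(\pi/2n)\ge2/n^2$.

It remains to identify the kernel. If $h\ne h^-$, we can lower $h$ by one at a
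minimal site of $\{h>h^-\}$ and stay in $\Omega$. Thus $\Omega$ is connected by
single-site moves, and the kernel of $\opL$ consists of the constants.
\end{proof}

\subsection{Lower bounds}
We use the diagonal sums of \cite{Wilson04}. Let
\[
 S_k=\sum_{v\in D_k}\bigl(h(v)-\EE h(v)\bigr).
\]
Only finitely many terms are nonzero, and $S_0=S_n=0$. Under
Assumption~\ref{ass:free}, the barriers can be dropped from the definitions of
$A_v$ and $B_v$ on $D_1\cup\dots\cup D_{n-1}$. For $v=(i,j)$ in this set we then
have
\[
 B_v+A_{v+(1,1)}=h(i+1,j)+h(i,j+1),
\]
because the two terms on the left are the minimum and the maximum of those on
the right. Subtracting the means and summing along $D_k$ gives
\begin{equation}\label{eqn:harmonic}
 P_kS_k=\tfrac12(S_{k-1}+S_{k+1}),\qquad 1\le k\le n-1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(1) The computation is the classical one for successive overrelaxation
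\cite{Young}. Let $F_\sigma$ be the sum of $\sin(\pi k/n)S_k$ over the $k$ of
parity $\sigma$, and let $\rho=\cos(\pi/n)\in(0,1)$. By \eqref{eqn:harmonic},
\[
 E_\od F_\od=\rho F_\ev,\qquad E_\ev F_\ev=\rho F_\od .
\]
The function $F_\ev+F_\od$ is strictly increasing in $h$, hence nonzero. So
$F_\ev$ and $F_\od$ are both nonzero. They have correlation $\rho<1$, and are
therefore linearly independent. Moreover,
\[
 T_\od F_\od=-(1-\gamma)F_\od+(2-\gamma)\rho F_\ev,\qquad T_\od F_\ev=F_\ev,
\]
and likewise with the parities exchanged.

On the span of $F_\ev$ and $F_\od$, the operator $K$ thus has determinant
$(1-\gamma)^2$ and trace $(2-\gamma)^2\rho^2-2(1-\gamma)$. Order its two
eigenvalues so that $|\lambda_1|\ge1-\gamma\ge|\lambda_2|$. They satisfy
\[
 (1-\lambda_1)(1-\lambda_2)=(2-\gamma)^2\sin^2(\pi/n).
\]
Since $|1-\lambda_2|\ge\gamma$, we obtain
$1-|\lambda_1|\le\min\{\gamma,4\pi^2/(\gamma n^2)\}$. For $s=\trel(K)$ we have
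$\frac12\ge|\lambda_1|^s\ge1-s(1-|\lambda_1|)$, and the claim follows.

(2) We may assume $n\ge5$. By \eqref{eqn:harmonic}, the function
$k\mapsto\ip{S_k}{S_l}$ is affine on $[0,l]$ and on $[l,n]$. For
$1\le k\le l\le n-1$ this gives
\[
 \ip{S_k}{S_l}=\frac kl\norm{S_l}^2=\frac{n-l}{n-k}\norm{S_k}^2 .
\]
So $\norm{S_k}^2/(k(n-k))$ does not depend on $k$, and it is positive because
$|\Omega|\ge2$. Take $k=\lfloor n/4\rfloor+1$ and $l=n-k$. The correlation of
$S_k$ and $S_l$ is then $k/(n-k)>1/3$.

Let $K'$ be the local chain, and suppose that $s=\trel(K')$ satisfies
$2Rs<l-k$. Given the initial state, the values of $S_k$ and $S_l$ after $s$
steps depend on disjoint sets of the variables $\zeta$. They are therefore
conditionally independent. By stationarity,
\[
 \ip{S_k}{S_l}=\EE\bigl[(K')^sS_k\cdot(K')^sS_l\bigr]
 \le\tfrac14\norm{S_k}\,\norm{S_l},
\]
which is a contradiction. Hence $2Rs\ge n-2k\ge n/2-2$.
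\end{proof}

\end{document}
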